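\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}[section]
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\tr}{\mathrm{tr}}

\title{Maximin tests of multivariate linear hypotheses:\\
triangular invariance and the limits of the Hunt--Stein property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}ABSTRACT\end{center}

\noindent We study the finite-sample maximin power of tests in multivariate
regressions with an unknown covariance matrix. The usual tests are invariant
under the full linear group, to which the Hunt--Stein theorem does not apply.
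We determine when this invariance costs power. Consider $p$ equations with
Gaussian errors, $q$ restrictions on each equation, and rank-one alternatives
at a given distance from the null hypothesis. We show that a fully invariant
maximin test exists if and only if $\min(p,q)=1$, whatever the level, the
distance and the sample size. On the positive side, we obtain least favourable
distributions in every dimension by a \emph{sweeping} argument on a triangular
canonical form. It follows that Hotelling's $T^2$ test and the
multiple-correlation ($R^2$) test are maximin and most stringent. The $T^2$
test keeps these properties under multivariate Student errors, including Cauchy
errors. On the negative side, when $\min(p,q)\ge 2$, some exact test has
strictly higher power than every fully invariant test, uniformly over the
alternatives considered. The same holds for tests of independence between two
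vectors of dimension at least two, provided one has dimension at least three.

\medskip
\noindent JEL classification: C12; C30; C44.

\section{Introduction}

The optimality theory of multivariate tests rests largely on invariance.
Hotelling's $T^2$ test and the $R^2$ test are uniformly most powerful among
invariant tests, and the classical tests of the general linear hypothesis
(Wilks, Lawley--Hotelling, Pillai, Roy) are all invariant. Comparisons with
\emph{arbitrary} tests mostly concern admissibility, or minimax properties
against very close or very distant alternatives.\footnote{See Simaika (1941)
and Kariya (1981) for optimality within invariant classes, Stein (1956) and
Kiefer and Schwartz (1965) for admissibility, and Giri and Kiefer (1964a) and
Schwartz (1967) for local and asymptotic minimaxity.} The standard route to an
exact maximin property is the Hunt--Stein theorem. It requires an amenable
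group, and the full linear group is not amenable in dimension two or more.
Stein showed that the conclusion itself can fail for this group, in problems
about covariance matrices [see James and Stein (1961), Lehmann and Romano (2005,
Section 8.5)]. This leaves open whether it holds for the multivariate linear
hypothesis.

The exact results we know of concern $T^2$ and $R^2$ under normality. Giri,
Kiefer and Stein (1963) reduced the $T^2$ problem to finding a nonnegative
solution of an integral equation, and solved it for three bivariate
observations. Linnik, Pliss and Shalaevskii (1966) treated four bivariate
observations, and Giri and Kiefer (1964b) the simplest case of $R^2$.
Shalaevskii (1971) continued this analytic programme for both tests, and some
accounts credit him with the general Gaussian case of $T^2$. We have not been
able to consult his memoirs. For any Gaussian case of Theorem \ref{th:pos} which
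they contain, we claim only a new proof. We know of no exact result for
non-Gaussian errors, and of none which decides the question when there are
several equations and several restrictions.

Here we consider a regression with $p$ equations and $q$ restrictions on each
one. The alternatives have rank one and lie at a fixed distance from the null
hypothesis; the rank condition is automatic when $\min(p,q)=1$. For every level,
distance and sample size, we prove that:
\begin{itemize}
\item[(a)] the $T^2$ test is maximin in every dimension, with Gaussian errors or
with multivariate Student errors of any degrees of freedom, and the $R^2$ test
is maximin in every dimension;
\item[(b)] with Gaussian errors and $\min(p,q)\ge2$, no fully invariant test is
maximin;
\item[(c)] conclusion (b) extends to Student errors when $p\ge3$, and to tests
of independence when $\max(p,q)\ge3$.
\end{itemize}
In the Gaussian linear model, the Hunt--Stein conclusion thus holds for these
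alternatives exactly when $\min(p,q)=1$.

Our reduction resembles the method applied to exogeneity tests by Doko Tchatoka
and Dufour (2017). They condition on the regressors, let an unknown random scale
cancel, and use a triangular transformation to reach a canonical form in which
the null distribution is pivotal and power depends on one vector. They do not
study optimality. Similar steps give a single canonical form for all our
problems. The use of the triangular group for minimax purposes is much older,
and the Gaussian form with $q=1$ is that of Giri, Kiefer and Stein (1963).

The new ingredient in (a) is that we never solve the integral equation. We start
from the trivial solution located at the null hypothesis and push its mass
outwards, in steps which preserve the equation and never overshoot the required
distance. This resembles balayage in potential theory. The triangular structure
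lets us build each step one coordinate at a time. For (b) and (c), we show that
a second restriction imposes a second condition on the least favourable
distribution, which is incompatible with the first.

Section \ref{s:model} states the models and Section \ref{s:tests} describes the
invariant tests. The canonical form is given in Section \ref{s:canon}. Section
\ref{s:pos} contains the maximin results, and Section \ref{s:neg} the
impossibility result. Section \ref{s:concl} concludes. Auxiliary lemmas and all
proofs appear in the Appendix.

We write $I_m$ for the identity matrix, $\iota_j$ for the $j$-th coordinate
vector, $\|\cdot\|$ for the Euclidean norm and $\|\cdot\|_{\rm op}$ for the
operator norm. For $d\in\R_+^p$, we set $|d|=d_1+\dots+d_p$. Further,
$(a)_m=a(a+1)\cdots(a+m-1)$, and $\chi_m$ is the positive square root of a
$\chi^2_m$ variable. $\mathcal T$ is the group of $p\times p$ lower triangular
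matrices with positive diagonal, and $\mathcal O(m)$ is the orthogonal group.
Tests may be randomized.

\section{Framework}\label{s:model}

Let $p\ge1$, $q\ge1$ and $n\ge p$ be integers, and set $N=n+q$. We consider two
models. The first is the usual orthogonal reduction of a regression with $p$
equations, $q$ tested coefficients per equation and $n$ residual degrees of
freedom.

\begin{assumption}\label{a:L}\textsc{Linear hypothesis.}
We observe $Z_1\in\R^{p\times q}$ and $Z_2\in\R^{p\times n}$, where
\begin{equation}
Z=[Z_1,\,Z_2]=[M,\,0]+w^{-1/2}\,\Gamma\mathcal E .
\end{equation}
The matrices $M\in\R^{p\times q}$ and $\Gamma\in\mathcal T$ are unknown, and
$\mathcal E$ has independent $\mathrm N(0,1)$ entries. For a given
$\nu\in(0,\infty]$, the scalar $w$ is independent of $\mathcal E$, with $w=1$ if
$\nu=\infty$ and $w\sim\chi^2_\nu/\nu$ otherwise. With $\Sigma=\Gamma\Gamma'$
and $\delta>0$, the hypotheses are
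\begin{equation}
H_0:M=0,\qquad
H_1(\delta):\ \mathrm{rank}(M)=1,\ \ \tr(M'\Sigma^{-1}M)=\delta .
\end{equation}
\end{assumption}

The errors are Gaussian when $\nu=\infty$. Otherwise they are jointly
multivariate Student, as in Zellner (1976), and $\nu=1$ gives the Cauchy case.

\begin{assumption}\label{a:C}\textsc{Independence hypothesis.}
We observe $Z\in\R^{p\times N}$ and $X\in\R^{q\times N}$. The columns of
$[Z',X']'$ are i.i.d.\ Gaussian, with mean zero and an unknown nonsingular
covariance matrix. Under $H_0$, $Z$ and $X$ are independent. Under
$H_1(\delta)$, exactly one population canonical correlation $\rho$ is nonzero,
and $N\rho^2/(1-\rho^2)=\delta$. In this model we set $\nu=N$ and
$Z_1=ZX'(XX')^{-1/2}$.
\end{assumption}

An intercept or other untested fixed regressors would add columns with
unrestricted means. Nothing below changes in that case: the translations of
these columns can be adjoined to the groups we use, which remain amenable.

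Fix $\alpha\in(0,1)$. A level-$\alpha$ test is \emph{maximin} against
$H_1(\delta)$ if it maximizes the infimum of the power over $H_1(\delta)$ among
all level-$\alpha$ tests. It is \emph{most stringent} if it minimizes the
supremum, over all alternatives, of the difference between the power envelope
and its own power.

\section{Invariant tests}\label{s:tests}

In both models, define $L\in\mathcal T$, $x\in\R^{p\times q}$ and
$B\in\R^{p\times p}$ by
\begin{equation}\label{e:B}
LL'=ZZ',\qquad x=L^{-1}Z_1,\qquad B=xx'.
\end{equation}
We call a test \emph{fully invariant} if it is a function of the eigenvalues of
$B$. These are the classical maximal invariants when the variables may undergo
arbitrary nonsingular linear transformations [see Muirhead (1982, Chapters
10--11)]. The statistics of Wilks, Lawley--Hotelling, Pillai and Roy are
$\det(I_p-B)$, $\tr[B(I_p-B)^{-1}]$, $\tr(B)$ and $\|B\|_{\rm op}$.

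When $q=1$, the only nonzero eigenvalue is $\|x\|^2$. It equals $T^2/(n+T^2)$
under Assumption \ref{a:L}, where $T^2=nZ_1'(Z_2Z_2')^{-1}Z_1$. Under Assumption
\ref{a:C}, it is the $R^2$ of the regression of $X$ on $Z$. The $T^2$ and $R^2$
tests therefore both take the form
\begin{equation}\label{e:test}
\varphi_C=\mathbf 1\{\|x\|^2>C\},
\end{equation}
where $C\in(0,1)$ is chosen to give size $\alpha$. By the usual noncentral
distribution theory, the power of $\varphi_C$ at every point of $H_1(\delta)$ is
\begin{equation}\label{e:power}
\beta(\delta)=\P\big[F(p,\,N-p;\ w\delta)>F_\alpha(p,\,N-p)\big].
\end{equation}
Here the noncentrality $w\delta$ is random if $\nu<\infty$, with
$w\sim\chi^2_\nu/\nu$, and $F_\alpha$ is the central critical value. The
function $\beta$ is increasing.

\section{Triangular invariance and canonical form}\label{s:canon}

The whole matrix $B$ is unchanged when $Z$ is premultiplied by an element of
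$\mathcal T$. Since $\mathcal T$ is solvable, restricting attention to $B$ costs
no maximin power.

\begin{proposition}\label{p:HS}\textsc{Reduction by triangular invariance.}
Suppose Assumption \ref{a:L} holds, or Assumption \ref{a:C} holds with $q=1$.
For every level-$\alpha$ test, there is a level-$\alpha$ test which depends only
on $B$ and whose infimum power over $H_1(\delta)$ is at least as large.
\end{proposition}

To describe the law of $B$, let $\Lambda$ be a random element of $\mathcal T$
with independent entries $\Lambda_{jj}\sim\chi_{N-j+1}$ and
$\Lambda_{ij}\sim\mathrm N(0,1)$ for $i>j$. Define a constant $\kappa$ and a
variable $S$, independent of $\Lambda$, by
\begin{equation}
(\kappa,\,S)=
\begin{cases}
\big(e^{-\delta/2},\ 1\big)&\text{if }\nu=\infty,\\[2pt]
\big((1+\delta/\nu)^{-\nu/2},\ \chi^2_\nu/(\nu+\delta)\big)&\text{if }\nu<\infty .
\end{cases}
\end{equation}
For $v\in\R^p$ with $\|v\|^2=\delta$, set
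\begin{equation}\label{e:Fv}
Y=\Lambda'v,\qquad F_v(B)=\E\,f(S\,Y'BY),\qquad
f(z)=\sum_{m\ge0}\frac{z^m}{4^m\,m!\,(q/2)_m},
\end{equation}
where the expectation is taken over $(S,\Lambda)$ with $B$ fixed.

\begin{proposition}\label{p:canon}\textsc{Canonical form.}
Suppose Assumption \ref{a:L} or Assumption \ref{a:C} holds. Under $H_0$, $x$ has
density proportional to $\det(I_p-xx')^{(n-p-1)/2}$ on
$\mathcal X=\{x:\|x\|_{\rm op}<1\}$. To each point of $H_1(\delta)$ corresponds
a vector $v$ with $\|v\|^2=\delta$ such that every test $\varphi(B)$ has power
\begin{equation}\label{e:pow}
\kappa\,\E_0[\varphi(B)F_v(B)],
\end{equation}
where $\E_0$ is the null expectation. Every such $v$ occurs, and the power is
continuous in $v$.
\end{proposition}

Thus $B$ is pivotal under $H_0$, and the alternative reduces to a sphere. The
length of $Y$ has the same law for all $v$ on this sphere: since
$\Lambda\Lambda'$ is a standard Wishart matrix,
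\begin{equation}\label{e:norm}
\|Y\|^2\sim\|v\|^2\chi^2_N .
\end{equation}
The direction of $Y$ depends on $v$ and is in general not independent of its
length. A uniform prior on $v$ therefore need not lead to a fully invariant
test.

\section{Maximin properties of the $T^2$ and $R^2$ tests}\label{s:pos}

In this section $q=1$, so $x$ is a vector and $f(z)=\cosh\sqrt z$.

\subsection{Least favourable distributions}

For $d\in\R_+^p$, let $v=(\pm\sqrt{d_1},\dots,\pm\sqrt{d_p})'$ have independent
fair signs. By the independence of the entries of $\Lambda$,
\begin{equation}\label{e:K}
K(d,x):=\E\cosh(x'\Lambda'v)
=\prod_{j=1}^p e^{\tau_jx_j^2/2}\,k_{N-j+1}(d_jx_j^2),
\end{equation}
where
\begin{equation}
\tau_j=\sum_{i>j}d_i,\qquad k_m(z)=\E\cosh(\sqrt z\,\chi_m).
\end{equation}
Set $J(d,x)=\E\,K(d,\sqrt S\,x)$. When $|d|=\delta$, this is the average of
$F_v(xx')$ over the signs. We need a mixture of the functions $J(d,\cdot)$ with
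$|d|=\delta$ which is constant on the boundary $\|x\|^2=C$ of the rejection
region. We begin with one coordinate.

\begin{lemma}\label{l:one}\textsc{Absorption of Gaussian noise by a chi variable.}
Let $m\ge2$ and $a,b\ge0$. There is a probability measure $P_m(a,b;\cdot)$ on
$[0,a+b]$, weakly continuous in $(a,b)$, such that
\begin{equation}
e^{bz/2}\,k_m(az)=\int k_m(sz)\,P_m(a,b;\rd s)\qquad\text{for all }z\ge0 .
\end{equation}
\end{lemma}

The bound $s\le a+b$ is the essential point. It means that the variance
$a+b-s$ left unused by one coordinate is nonnegative. The triangular form of
\eqref{e:K} allows us to pass it on to the next coordinate.

\begin{lemma}\label{l:step}\textsc{Sweeping step.}
For each $t>0$, there is a Markov kernel $Q_t$ on $\R^p_+$ such that
$Q_t(d,\cdot)$ is carried by $\{d^*:|d^*|\le|d|+t\}$ and
\begin{equation}\label{e:step}
\int K(d^*,x)\,Q_t(d,\rd d^*)=e^{t\|x\|^2/2}K(d,x)\qquad\text{for all }x\in\R^p.
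\end{equation}
\end{lemma}

The measure $Q_t(0,\cdot)$ is an analogue of the priors of Kiefer and Schwartz
(1965). In the Gaussian model, it makes $\varphi_C$ a Bayes test, but it is
spread over many distances and so yields no maximin property. Lemma
\ref{l:step} can be applied from \emph{every} starting point $d$, and this lets
us move all the mass to a single distance.

\begin{proposition}\label{p:lf}\textsc{Existence of a least favourable distribution.}
For all $\delta>0$, $C\in(0,1)$ and $\nu\in(0,\infty]$, there is a probability
measure $\lambda$ on $\{d\in\R_+^p:|d|=\delta\}$ such that
$\int J(d,x)\,\lambda(\rd d)$ is constant on $\{x:\|x\|^2=C\}$.
\end{proposition}

For $\nu=\infty$, this says that the integral equation of Giri, Kiefer and Stein
(1963) always has a nonnegative solution. The case $\nu=N$ corresponds to the
equation of Giri and Kiefer (1964b).

\subsection{Maximin and most stringent tests}

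\begin{theorem}\label{th:pos}\textsc{Maximin property of the $T^2$ and $R^2$ tests.}
Let $q=1$, and suppose Assumption \ref{a:L} (with any $\nu$) or Assumption
\ref{a:C} holds. For all $p\ge1$, $n\ge p$, $\alpha\in(0,1)$ and $\delta>0$, the
test \eqref{e:test} is maximin against $H_1(\delta)$ and against
$\bigcup_{\delta'\ge\delta}H_1(\delta')$. The maximin power is $\beta(\delta)$
in \eqref{e:power}. The test is also most stringent.
\end{theorem}

No moments are required of the errors, and $p$ may be as large as $n$. In
particular, the low power of $T^2$ when $p$ is close to $n$ cannot be improved
uniformly over $H_1(\delta)$ by any other test.

The theorem also applies to instrumental-variable regressions. Let
$(y_t,W_t,Z_t)$, $t=1,\dots,N$, be i.i.d.\ centered Gaussian vectors with an
unknown nonsingular covariance matrix, where $Z_t\in\R^p$ and $p<N$. Suppose
that $y_t-W_t'\theta$ is uncorrelated with $Z_t$, where $\theta$ is unknown and
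need not be identified.

\begin{corollary}\label{c:AR}\textsc{Maximin property of the Anderson--Rubin test.}
In this model, the Anderson and Rubin (1949) test of $\theta=\theta_0$ is
maximin against the alternatives under which the population multiple
correlation between $y_t-W_t'\theta_0$ and $Z_t$ is at least $\rho$, for every
$\rho\in(0,1)$.
\end{corollary}

\section{Power loss of fully invariant tests}\label{s:neg}

We now allow $q\ge2$. Let $U$ be uniform on the unit sphere of $\R^p$. By
\eqref{e:Fv} and \eqref{e:norm}, the average of $F_v(OBO')$ over
$O\in\mathcal O(p)$ does not depend on $v$ and equals
\begin{equation}\label{e:Fbar}
\bar F(B)=\sum_{m\ge0}g_m\,\E(U'BU)^m,\qquad
g_m=\frac{(\delta/2)^m(N/2)_m\,\E[S^m]}{m!\,(q/2)_m}>0 .
\end{equation}
The null law of $B$ is orthogonally invariant. Hence a fully invariant test
$\varphi$ has the constant power $\kappa\E_0[\varphi\bar F]$ on $H_1(\delta)$.
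By the Neyman--Pearson lemma, the most powerful fully invariant test is
\begin{equation}
\varphi^*=\mathbf 1\{\bar F(B)>c\},
\end{equation}
where $c>1$ gives size $\alpha$. Denote its power by $\beta^*$.

\begin{theorem}\label{th:neg}\textsc{Fully invariant tests are not maximin.}
Let $\min(p,q)\ge2$, $n\ge p$, $\alpha\in(0,1)$ and $\delta>0$. Suppose one of
the following holds:
\begin{itemize}
\item[(i)] Assumption \ref{a:L} with $\nu=\infty$;
\item[(ii)] Assumption \ref{a:L} with $\nu<\infty$ and $p\ge3$;
\item[(iii)] Assumption \ref{a:C} with $\max(p,q)\ge3$.
\end{itemize}
Then there is a level-$\alpha$ test whose infimum power over $H_1(\delta)$ is
strictly larger than $\beta^*$.
\end{theorem}

The reason is the following. If $\varphi^*$ were maximin, some mixture of the
$F_v$ would be constant on the surface $\bar F=c$. When $q=1$, this surface is a
single orbit of $\mathcal O(p)$, and the dependence between the direction and
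the length of $Y$ can be compensated on that orbit. When $\min(p,q)\ge2$, the
surface contains a continuum of orbits, which weight the length of $Y$
differently. No mixture compensates on all of them.

The better test is invariant under the triangular group, and may depend on
$\delta$. It is more powerful at every point of $H_1(\delta)$ than each of the
four classical tests. This is compatible with the local minimaxity of Pillai's
test [Schwartz (1967)], which is a first-order statement as $\delta\to0$.

\begin{corollary}\label{c:class}\textsc{Classification for the Gaussian linear hypothesis.}
Suppose Assumption \ref{a:L} holds with $\nu=\infty$. For any $n\ge p$,
$\alpha\in(0,1)$ and $\delta>0$, a fully invariant test which is maximin against
$H_1(\delta)$ exists if and only if $\min(p,q)=1$.
\end{corollary}

\section{Conclusion}\label{s:concl}

Conditioning and triangular invariance reduce the linear hypothesis and the
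independence hypothesis to one canonical form. With a single restriction, a
sweeping argument on this form yields least favourable distributions in every
dimension. The $T^2$ and $R^2$ tests are therefore maximin and most stringent,
and for $T^2$ this remains true under heavy-tailed Student errors. With several
equations and several restrictions, full invariance always lowers the maximin
power against rank-one alternatives in the Gaussian model.

Theorem \ref{th:neg} does not give the size of this loss, and it does not
concern alternatives of higher rank. It also leaves two cases undecided: $p=2$
with Student errors, and $p=q=2$ in the independence problem.

\appendix
\bigskip
\begin{center}APPENDIX\end{center}

\section{Auxiliary lemmas}

The three lemmas below are used in the proof of Theorem \ref{th:neg}.

\begin{lemma}\label{l:haar}\textsc{Averages over the orthogonal group.}
Let $p\ge2$, let $O$ be uniform on $\mathcal O(p)$, and let $h:\R^p\to\R$ be
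continuous. For $y\ne0$ and $i\ne j$,
\begin{equation}
\E\big[h(O'y)(O_{pi}^2-O_{pj}^2)\big]
=\frac{p}{p-1}\Big(\frac{y_p^2}{\|y\|^2}-\frac1p\Big)\,
\E\big[h(\|y\|U)(U_i^2-U_j^2)\big].
\end{equation}
\end{lemma}

\begin{proof}
Let $o_1,\dots,o_p$ be the columns of $O$ and $\bar y=y/\|y\|$. The matrix
$A=\E[h(O'y)(o_io_i'-o_jo_j')]$ is symmetric, has trace zero, and commutes with
every orthogonal matrix which fixes $y$. Hence
$A=(\bar y'A\bar y)(p\bar y\bar y'-I_p)/(p-1)$. Since $O'\bar y$ is distributed
as $U$, the $(p,p)$ entry gives the result.
\end{proof}

\begin{lemma}\label{l:mom}\textsc{Dependence between direction and length.}
Let $\|v\|^2=\delta$, $u=v_p^2/\delta$ and $Y=\Lambda'v$. For $m\ge1$,
\begin{equation}
\frac{\E[\,Y_p^2\,\|Y\|^{2m-2}]}{\E\|Y\|^{2m}}
=\frac{(N-p+1)\,u}{2}\int_0^1(1-s)^{N/2-1}(1-s+su)^{m-1}\,\rd s .
\end{equation}
\end{lemma}

\begin{proof}
By homogeneity, take $\delta=1$. With $A=\Lambda\Lambda'$, we have
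$\|Y\|^2=v'Av$ and $Y_p^2=u\Lambda_{pp}^2=u/(A^{-1})_{pp}$. For $|z|<1$,
weighting the law of $A$ by $(1-z)^{N/2}e^{zv'Av/2}$ gives the Wishart law with
inverse scale matrix $I_p-zvv'$. Under that law,
$1/(A^{-1})_{pp}\sim\chi^2_{N-p+1}/(1-zu)$. Therefore
\[
\E\big[Y_p^2e^{z\|Y\|^2/2}\big]=(N-p+1)\,u\,(1-z)^{-N/2}(1-zu)^{-1}.
\]
Compare the coefficients of $z^{m-1}$ and use $\E\|Y\|^{2m}=2^m(N/2)_m$. The
ratio in the lemma equals
\[
\frac{(N-p+1)u}{2}\sum_{k=0}^{m-1}\binom{m-1}{k}u^k\,
\frac{k!\,(N/2)_{m-1-k}}{(N/2)_m}.
\]
The last fraction is $\int_0^1s^k(1-s)^{N/2+m-2-k}\,\rd s$, and the binomial
theorem completes the proof.
\end{proof}

\begin{lemma}\label{l:kummer}\textsc{Convexity of a ratio of Kummer functions.}
Let $a>b\ge1$, $0<z<1$ and $\Phi(y)=\sum_{m\ge0}(a)_my^m/[(b)_m\,m!]$. Then
$\Phi(zy)/\Phi(y)$ has a strictly positive second derivative at every $y>0$.
\end{lemma}

\begin{proof}
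Set $h(y)=y\Phi'(y)/\Phi(y)-y$. Kummer's equation $y\Phi''+(b-y)\Phi'=a\Phi$
gives the first identity below, and differentiation gives the other two:
\begin{gather}
yh'+h^2+(b-1)h=y(a-b-h),\label{e:r1}\\
yh''+(b+2h+y)h'=a-b-h,\label{e:r2}\\
yh'''+(b+1+2h+y)h''=-2h'(1+h').\label{e:r3}
\end{gather}
We have $h(0)=0$ and $h'(0)=(a-b)/b>0$. At a first positive zero of $h'$, we
would have $h>0$ and $h''\le0$. But \eqref{e:r1} would give $a-b-h>0$, and then
\eqref{e:r2} would give $h''>0$. So $h'>0$ on $[0,\infty)$.

By \eqref{e:r3}, $h''(0)<0$. At a first positive zero of $h''$, we would have
$h'''\ge0$, which contradicts \eqref{e:r3}. So $h''<0$ on $[0,\infty)$.

It follows that $\ell(y):=y^2(\log\Phi)''(y)=yh'(y)-h(y)$ is strictly
decreasing. The second derivative of $\log[\Phi(zy)/\Phi(y)]$ is
$[\ell(zy)-\ell(y)]/y^2>0$, which implies the claim.
\end{proof}

\section{Proofs}

We use two classical results.

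\emph{Hunt--Stein theorem} [Kiefer (1957), Bondar and Milnes (1981), Lehmann and
Romano (2005, Sections 6.5 and 8.5)]. Let a second countable, locally compact,
amenable group act continuously on a Euclidean sample space and preserve a
dominated family $\{P_\vartheta\}$. For every test $\varphi$, there is an
invariant test $\psi$ such that
$\inf_g\E_{g\vartheta}\varphi\le\E_\vartheta\psi\le\sup_g\E_{g\vartheta}\varphi$
for all $\vartheta$. Solvable groups, compact groups and their products are
amenable.

\emph{Bartlett decomposition} [Muirhead (1982, Chapters 2--3), Eaton (1989,
Chapter 7)]. Let $Z$ be a $p\times N$ matrix of independent $\mathrm N(0,1)$
variables, and let $LL'=ZZ'$ with $L\in\mathcal T$. Then $L$ is distributed as
$\Lambda$ and is independent of $L^{-1}Z$, which is uniform on the matrices with
orthonormal rows. If $N\ge p+q$, the first $q$ columns of $L^{-1}Z$ have the
density stated in Proposition \ref{p:canon}.

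\begin{proof}[\textsc{Proof of Proposition \ref{p:HS}}]
Under Assumption \ref{a:L}, let $\mathcal T\times\mathcal O(q)\times\mathcal
O(n)$ act by $(Z_1,Z_2)\mapsto(gZ_1O_1',\,gZ_2O_2')$. This group is amenable and
preserves $H_0$ and $H_1(\delta)$. It maps $L$ to $gL$, so $B$ is invariant.
Taking $g=L^{-1}$ leads to a point with $Z_1Z_1'=B$ and $Z_2Z_2'=I_p-B$. These
equations determine $Z_1$ and $Z_2$ up to right orthogonal factors, so $B$ is a
maximal invariant.

Under Assumption \ref{a:C} with $q=1$, use the amenable group of maps
$(Z,X)\mapsto(gZO',\,aXO')$, where $g\in\mathcal T$, $a\neq0$ and
$O\in\mathcal O(N)$. It preserves the hypotheses and $B$. Each orbit contains a
point with $X=\iota_1'$ and $Z=[x,Z_2]$, where $Z_2Z_2'=I_p-B$. The
transformations which fix $X$ can change the sign of $x$ and multiply $Z_2$ on
the right by any orthogonal matrix. So $B$ is again a maximal invariant.

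In both cases the Hunt--Stein theorem gives the result.
\end{proof}

\begin{proof}[\textsc{Proof of Proposition \ref{p:canon}}]
Under Assumption \ref{a:L} and $H_1(\delta)$, write $\Gamma^{-1}M=vh'$ with
$\|v\|^2=\delta$ and $\|h\|=1$. Condition on $w$ and premultiply $Z$ by
$\sqrt w\,\Gamma^{-1}\in\mathcal T$. This does not change $x$, and the data
become
\begin{equation}\label{e:cf}
[\sqrt w\,vh',\,0]+\mathcal E .
\end{equation}

Under Assumption \ref{a:C}, write $Z=\Pi X+\Gamma\mathcal E$, with
$\Gamma\in\mathcal T$ and $\mathcal E$ standard Gaussian and independent of $X$.
Let $\Sigma_X$ be the covariance matrix of a column of $X$. Under $H_1(\delta)$,
we have $\Gamma^{-1}\Pi=N^{-1/2}va'$, where $a'\Sigma_Xa=1$ and
$\|v\|^2=N\rho^2/(1-\rho^2)=\delta$. Condition on $X$. Premultiply $Z$ by
$\Gamma^{-1}$, and postmultiply it by an orthogonal matrix whose first $q$
columns are $X'(XX')^{-1/2}$. We obtain \eqref{e:cf} again, with
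$w=a'XX'a/N\sim\chi^2_N/N$ and a unit vector $h$ which depends on $X$.

In both models every $v$ occurs, and $H_0$ corresponds to $v=0$. The null law of
$x$ follows from the Bartlett decomposition. The likelihood ratio of
\eqref{e:cf} with respect to $v=0$ is $\exp(\sqrt w\,v'Lxh-w\delta/2)$, and
under $v=0$ the matrix $L$ is independent of $x$ and distributed as $\Lambda$.
Neither $\varphi(xx')$ nor the null law of $x$ changes under $x\mapsto xO$, so
we may average over $h$ uniform on the unit sphere of $\R^q$. Since
$\E e^{b'h}=f(\|b\|^2)$, the conditional power is
\[
e^{-w\delta/2}\,\E_0\big[\varphi(B)\,\E_\Lambda f(w\,Y'BY)\big].
\]
For any function $\psi\ge0$, we have
$\E[e^{-w\delta/2}\psi(w)]=\kappa\,\E\psi(S)$, which gives \eqref{e:pow}.
Continuity in $v$ holds because the law of \eqref{e:cf} is continuous in total
variation.
\end{proof}

\begin{proof}[\textsc{Proof of Lemma \ref{l:one}}]
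The case $a=b=0$ is trivial, and by scaling we may assume $a+b=1$. Let $\phi$ be
the standard normal density. Let $\xi$ be a $\chi_m$ variable with a fair random
sign, so that its density is proportional to $|y|^{m-1}\phi(y)$. Let
$\eta\sim\mathrm N(0,1)$ be independent of $\xi$, and set
$\zeta=\sqrt a\,\xi+\sqrt b\,\eta$. A rotation of the $(\xi,\eta)$ plane shows
that the density of $\zeta$ at $y\ne0$ is proportional to
\[
\phi(y)\,\E\big|\sqrt a\,y+\sqrt b\,\eta\big|^{m-1}
=|y|^{m-1}\phi(y)\,\E\,h(|\eta|/|y|),
\]
where
$h(r)=\frac12\big(|\sqrt a+\sqrt b\,r|^{m-1}+|\sqrt a-\sqrt b\,r|^{m-1}\big)$.
The function $h$ is even and convex, hence nondecreasing on $[0,\infty)$. So
\[
\E\,h(|\eta|/|y|)=h(0)+\int_0^\infty\P\big[|\eta|>r|y|\big]\,\rd h(r),
\]
where $\rd h$ is a nonnegative measure. Polar coordinates give the formula of
Craig (1991),
\[
\P\big[|\eta|>r|y|\big]=\frac2\pi\int_0^{\pi/2}
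\exp\Big(-\frac{r^2y^2}{2\sin^2\vartheta}\Big)\,\rd\vartheta .
\]
Put $s=(1+r^2/\sin^2\vartheta)^{-1}$, and assign the term $h(0)$ to $s=1$. The
density of $\zeta$ is then a nonnegative mixture of the functions
$|y|^{m-1}e^{-y^2/(2s)}$ with $0<s\le1$. Each of these is a multiple of the
density of $\sqrt s\,\xi$. Integrating over $y$ shows that the normalized mixing
measure $P_m(a,b;\cdot)$ has mass one. The identity in the lemma is the
resulting expression for $\E e^{\sqrt z\,\zeta}$.

Finally, for general $(a,b)$, the moments
$\int s^jP_m(a,b;\rd s)=\E\zeta^{2j}/\E\xi^{2j}$ are polynomials in $(a,b)$. The
supports are locally bounded, so weak continuity follows.
\end{proof}

\begin{proof}[\textsc{Proof of Lemma \ref{l:step}}]
We draw $d_p^*,d_{p-1}^*,\dots,d_1^*$ in this order. Start with $b_p=t$. Given
$d^*_{j+1},\dots,d_p^*$, draw
\[
d_j^*\sim P_{N-j+1}(d_j,b_j;\cdot)\qquad\text{and set}\qquad
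b_{j-1}=b_j+d_j-d_j^* .
\]
Lemma \ref{l:one} applies because $N-j+1\ge2$, and it ensures $b_{j-1}\ge0$. By
weak continuity, this defines a Markov kernel $Q_t$. With
$\tau_j^*=\sum_{i>j}d_i^*$, we have $b_j=t+\tau_j-\tau_j^*$. In particular,
$b_0\ge0$ says that $|d^*|\le|d|+t$.

The $j$-th factor of $K(d^*,x)$ in \eqref{e:K} depends only on
$d_j^*,\dots,d_p^*$. By Lemma \ref{l:one}, its conditional expectation given
$d^*_{j+1},\dots,d_p^*$ is
\[
e^{(\tau_j^*+b_j)x_j^2/2}\,k_{N-j+1}(d_jx_j^2)
=e^{(t+\tau_j)x_j^2/2}\,k_{N-j+1}(d_jx_j^2),
\]
which is not random. Integrating out $d_1^*$, then $d_2^*$, and so on, gives
\eqref{e:step}.
\end{proof}

\begin{proof}[\textsc{Proof of Proposition \ref{p:lf}}]
Throughout, $x$ ranges over the sphere $\|x\|^2=C$. Let
$\Delta=\{d\in\R^p_+:|d|\le\delta\}$. By \eqref{e:norm},
\[
1\le K(d,\sqrt S\,x)\le k_N(S\delta C)\qquad\text{for }d\in\Delta .
\]
The upper bound is integrable. Indeed, if $\nu<\infty$, then
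$\sqrt{S\delta C}\,\chi_N\le\sqrt C\,(\chi_\nu^2+\chi_N^2)/2$ with $C<1$. So
$J(\cdot,x)$ is continuous on $\Delta$, and $J\ge1$.

We first show that, for each $t>0$, there are constants $\gamma\ge1$ and
$\sigma\in(0,1)$ such that
\begin{equation}\label{e:sub}
J(d,x)=\sigma\int J(d^*/\gamma,\,x)\,Q_t(d,\rd d^*)\qquad\text{for all }d\text{ and }x.
\end{equation}
If $\nu=\infty$, this is \eqref{e:step}, with $\gamma=1$ and
$\sigma=e^{-tC/2}$. If $\nu<\infty$, write $S=V/(\nu+\delta)$ with
$V\sim\chi^2_\nu$, and take $\gamma=1+tC/(\nu+\delta)$. Since
$K(d^*/\gamma,y)=K(d^*,y/\sqrt\gamma)$, \eqref{e:step} gives
\[
\int J(d^*/\gamma,x)\,Q_t(d,\rd d^*)
=\E\Big[e^{V/2-V/(2\gamma)}K\big(d,\sqrt{S/\gamma}\;x\big)\Big]
=\gamma^{\nu/2}J(d,x).
\]
The last equality is the change of variable $V\mapsto V/\gamma$ in the
$\chi^2_\nu$ density. So \eqref{e:sub} holds with $\sigma=\gamma^{-\nu/2}$.

Now let $\mathcal M$ be the set of nonnegative measures $\mu$ on $\Delta$ such
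that $\int J(d,x)\,\mu(\rd d)=1$ for every $x$. It contains the unit mass at
$d=0$. Its members have mass at most one, and it is weakly closed, so it is
weakly compact. Choose $\mu\in\mathcal M$ with the smallest total mass.

Suppose that $\mu\{|d|<\delta\}>0$. Then, for some $t>0$, the restriction
$\mu_1$ of $\mu$ to $\{|d|\le\delta-t\}$ is nonzero. Let $\mu_2$ be the image of
$\mu_1Q_t$ under $d^*\mapsto d^*/\gamma$. It has the same mass as $\mu_1$, and
it is carried by $\Delta$ by Lemma \ref{l:step}. By \eqref{e:sub}, the measure
$\mu-\mu_1+\sigma\mu_2$ belongs to $\mathcal M$. Its mass is smaller than that
of $\mu$, a contradiction.

Hence $\mu$ is carried by $\{|d|=\delta\}$. It is nonzero, and we take
$\lambda=\mu/\mu(\Delta)$.
\end{proof}

\begin{proof}[\textsc{Proof of Theorem \ref{th:pos}}]
Draw $d$ from the measure $\lambda$ of Proposition \ref{p:lf}, and form $v$ with
random signs. By Proposition \ref{p:canon}, the average power of a test
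$\varphi(B)$ is $\kappa\E_0[\varphi\bar J]$, where
$\bar J(x)=\int J(d,x)\lambda(\rd d)$. The function $\bar J$ is an average of
hyperbolic cosines of linear forms in $x$, so it is nondecreasing along rays
from the origin. It equals a constant $c_0$ on $\|x\|^2=C$. Therefore
$(\varphi_C-\varphi)(\bar J-c_0)\ge0$. If $\varphi$ has level $\alpha$, this
gives
\[
\kappa\E_0[\varphi\bar J]\le\kappa\E_0[\varphi_C\bar J]=\beta(\delta).
\]
So the infimum power of $\varphi$ over $H_1(\delta)$ is at most $\beta(\delta)$.
By Proposition \ref{p:HS}, the same bound holds for all level-$\alpha$ tests.
Since $\beta$ is increasing, $\varphi_C$ attains it on $H_1(\delta)$ and on
$\bigcup_{\delta'\ge\delta}H_1(\delta')$.

Nonsingular linear transformations of the variables (applied separately to $Z$
and $X$ under Assumption \ref{a:C}) preserve $H_0$ and act transitively on
$H_1(\delta)$. The power envelope is thus a constant $\bar\beta(\delta)$ on
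$H_1(\delta)$. For any level-$\alpha$ test, the supremum over $H_1(\delta)$ of
its gap to the envelope is at least $\bar\beta(\delta)-\beta(\delta)$, which is
the gap of $\varphi_C$. Taking the supremum over $\delta$ shows that $\varphi_C$
is most stringent.
\end{proof}

\begin{proof}[\textsc{Proof of Corollary \ref{c:AR}}]
The Anderson--Rubin test is the $R^2$ test for $X_t=y_t-W_t'\theta_0$ and $Z_t$.
Its infimum power is therefore $\beta(\delta)$, with
$\delta=N\rho^2/(1-\rho^2)$.

Conversely, take $(Z_t,X_t)$ from Assumption \ref{a:C} with $q=1$. Let $V_t$ be
standard Gaussian vectors, independent of each other and of the data, and set
$W_t=\iota_1X_t+V_t$ and $y_t=W_t'\theta_0+X_t$. The covariance matrix is
nonsingular, and $y_t-W_t'(\theta_0+\iota_1)=-V_t'\iota_1$ is uncorrelated with
$Z_t$. So these data satisfy the instrumental-variable model, and they satisfy it
with $\theta=\theta_0$ when $Z$ and $X$ are independent. Every level-$\alpha$
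test of $\theta=\theta_0$ thus induces a randomized level-$\alpha$ test of
independence. By Theorem \ref{th:pos}, its infimum power is at most
$\beta(\delta)$.
\end{proof}

\begin{proof}[\textsc{Proof of Theorem \ref{th:neg}}]
The independence problem and its fully invariant tests are symmetric in $Z$ and
$X$, so in case (iii) we may assume $p\ge3$. Thus, in all cases, either $p\ge3$,
or $p=2$ and $\nu=\infty$. Suppose that no level-$\alpha$ test $\varphi(B)$ has
power above $\beta^*$ at every $v$ on the sphere $\|v\|^2=\delta$. We derive a
contradiction. This suffices, because power is continuous and the sphere is
compact.

\medskip\noindent\emph{Step 1: a least favourable distribution.}
The power functions of the level-$\alpha$ tests $\varphi(B)$, minus $\beta^*$,
form a convex set of continuous functions on the sphere. This set is disjoint
from the open cone of strictly positive functions. By the Hahn--Banach and Riesz
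theorems, there is a probability measure $\lambda$ on the sphere under which no
such test has average power above $\beta^*$. Put $F=\int F_v\,\lambda(\rd v)$.
Then $\varphi^*$ is most powerful against the density $\kappa F$. By the
necessity part of the Neyman--Pearson lemma, there is a constant $c'$ such that,
almost everywhere on $\mathcal X$,
\begin{equation}\label{e:NP}
F(xx')\ge c'\ \text{ if }\bar F(xx')>c,\qquad
F(xx')\le c'\ \text{ if }\bar F(xx')<c .
\end{equation}

\noindent\emph{Step 2: $F=c$ on the whole surface $\bar F=c$.}
Let $r=\delta/(\nu+\delta)$, with $r=0$ if $\nu=\infty$, and let
$\mathcal D=\{x\in\R^{p\times q}:r\|x\|_{\rm op}^2<1\}\supseteq\mathcal X$. The
terms of degree $2m$ in $F(xx')$ and $\bar F(xx')$ are bounded by
$g_m\|x\|_{\rm op}^{2m}$, also for complex $x$. The series $\sum g_mb^m$ has
radius of convergence $1/r$, so both functions are analytic on $\mathcal D$.

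Along each ray from the origin, $\bar F(xx')$ starts at one and has a positive
derivative away from the origin. It tends to infinity at the end of the ray in
$\mathcal D$, because
\[
\bar F(xx')\ge\sum_{m\ge0}g_m\frac{(1/2)_m}{(p/2)_m}\|x\|_{\rm op}^{2m}.
\]
For $\nu=\infty$ this is clear. For $\nu<\infty$, the terms at
$\|x\|_{\rm op}^2=1/r$ are of exact order $m^{(n-p+\nu-1)/2}$, so the series
diverges there.

Consequently, $\mathcal S=\{x\in\mathcal D:\bar F(xx')=c\}$ is an analytic radial
graph over the unit sphere of $\R^{pq}$, hence a connected analytic manifold. It
meets the open set $\mathcal X$ because $0<\alpha<1$. By \eqref{e:NP} and
continuity, $F=c'$ on $\mathcal S\cap\mathcal X$. By analyticity, $F=c'$ on
$\mathcal S$. Averaging over $x\mapsto Ox$ gives $c'=c$.

\medskip\noindent\emph{Step 3: moment conditions.}
Let $Y=\Lambda'v$ with $v\sim\lambda$, and set $u=v_p^2/\delta$. For $m\ge1$,
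Lemma \ref{l:mom} gives
\begin{equation}\label{e:eps}
\varepsilon_m:=\frac{\E[Y_p^2\|Y\|^{2m-2}]}{\E\|Y\|^{2m}}-\frac1p
=\int_{(0,1]}z^{m-1}\,\omega(\rd z)-\frac1p .
\end{equation}
Here $\omega$ is the image of the finite measure
$\frac12(N-p+1)\,u\,(1-s)^{N/2-1}\rd s\,\lambda(\rd v)$ under $z=1-s+su$. It is
carried by $\{1\}$ if and only if $u\in\{0,1\}$ almost surely.

Let $\mathcal C$ be the curve of points $(b_1,b_2)\in\R_+^2$ such that
\begin{equation}\label{e:curve}
\sum_{m\ge0}g_m\,\E(b_1U_1^2+b_2U_2^2)^m=c .
\end{equation}
Take $(b_1,b_2)\in\mathcal C$ and $O=[o_1,\dots,o_p]\in\mathcal O(p)$. Since
$q\ge2$, the matrix $b_1o_1o_1'+b_2o_2o_2'$ equals $xx'$ for some
$x\in\mathcal S$, so $F$ equals $c$ there. Multiply this equality by
$O_{pi}^2-O_{pj}^2$, which has mean zero, and average over $O$. Lemma
\ref{l:haar} yields
\begin{equation}\label{e:cond}
\sum_{m\ge1}g_m\varepsilon_m\,
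\E\big[(b_1U_1^2+b_2U_2^2)^m(U_i^2-U_j^2)\big]=0\qquad\text{on }\mathcal C .
\end{equation}
Let $(b_*,0)$ be the point of $\mathcal C$ on the first axis. Steps 4 and 5 show
that $\omega$ is carried by $\{1\}$ and that all the $\varepsilon_m$ vanish.

\medskip\noindent\emph{Step 4: the case $p\ge3$.}
We use the formula $\E\prod_iU_i^{2m_i}=\prod_i(1/2)_{m_i}/(p/2)_{\sum m_i}$.
First evaluate \eqref{e:cond} with $(i,j)=(1,3)$ at $(b_*,0)$:
\begin{equation}\label{e:c1}
\sum_{m\ge1}a_m\varepsilon_m=0,\qquad
a_m=g_m\,b_*^m\,\frac{m\,(1/2)_m}{(p/2)_{m+1}}>0 .
\end{equation}
Next take $(i,j)=(2,3)$. Near $(b_*,0)$, the curve $\mathcal C$ defines $b_1$ as
a smooth function of $b_2$. Differentiate \eqref{e:cond} along $\mathcal C$ at
$b_2=0$. The derivative with respect to $b_1$ contributes nothing, because
$\E[U_1^{2m}(U_2^2-U_3^2)]=0$. Since
\[
\E\big[U_1^{2m-2}U_2^2(U_2^2-U_3^2)\big]=\frac{(1/2)_m}{(2m-1)(p/2)_{m+1}},
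\]
we obtain
\begin{equation}\label{e:c2}
\sum_{m\ge1}\frac{a_m\varepsilon_m}{2m-1}=0 .
\end{equation}
Together, \eqref{e:c1} and \eqref{e:c2} give
\[
\sum_{1\le l<m}a_la_m(\varepsilon_l-\varepsilon_m)
\Big(\frac1{2l-1}-\frac1{2m-1}\Big)=0 .
\]
By \eqref{e:eps}, $\varepsilon_m$ is nonincreasing, so every term is
nonnegative. Hence $\varepsilon_m$ is constant, and it is zero by \eqref{e:c1}.
The equality $\varepsilon_1=\varepsilon_2$ forces $\omega$ to be carried by
$\{1\}$.

\medskip\noindent\emph{Step 5: the case $p=2$, $\nu=\infty$.}
Write $(b_1,b_2)=(b+s,\,b-s)$ and $U_1^2-U_2^2=\cos\vartheta$, where $\vartheta$
is uniform on the circle. Set $G(b)=\sum_{m\ge0}g_mb^m$ and
$H(b)=\sum_{m\ge1}g_m\varepsilon_mb^m$. Equation \eqref{e:curve} reads
$\E\,G(b+s\cos\vartheta)=c$. Let $b_0>0$ solve $G(b_0)=c$. By the implicit
function theorem, near $s=0$ the curve is
\[
b=b_0-\frac{G''(b_0)}{4G'(b_0)}\,s^2+O(s^4).
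\]
Along it, \eqref{e:cond} with $(i,j)=(1,2)$ reads
\[
0=\E[H(b+s\cos\vartheta)\cos\vartheta]
=\frac s2H'(b)+\frac{s^3}{16}H'''(b)+O(s^5).
\]
The coefficients of $s$ and $s^3$ give $H'=0$ and $H'''G'=2H''G''$ at $b_0$. In
terms of $R=H'/G'$, these conditions are
\begin{equation}\label{e:R}
R(b_0)=0,\qquad R''(b_0)=0 .
\end{equation}
On the other hand, \eqref{e:eps} gives
\[
R(b)=\int\frac{G'(zb)}{G'(b)}\,\omega(\rd z)-\frac12 .
\]
Now $G'(b)$ is a multiple of $\Phi(\delta b/2)$, where $\Phi$ is the function of
Lemma \ref{l:kummer} with parameters $N/2+1>q/2+1$. By that lemma, $R''(b_0)>0$
unless $\omega$ is carried by $\{1\}$. So \eqref{e:R} forces $\omega$ to be
carried by $\{1\}$ and to have mass $1/2$. All the $\varepsilon_m$ then vanish.

\medskip\noindent\emph{Step 6: contradiction.}
We now know that $u\in\{0,1\}$ almost surely. Let $\pi_1=\lambda\{u=1\}$. Since
$Y_p^2=\delta u\Lambda_{pp}^2$, the condition $\varepsilon_1=0$ says that
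$\pi_1(N-p+1)/N=1/p$. For $m\ge2$, it follows that
\[
\frac{\E Y_p^{2m}}{\E\|Y\|^{2m}}
=\frac1p\prod_{j=1}^{m-1}\Big(1-\frac{p-1}{N+2j}\Big)
>\frac1p\prod_{j=1}^{m-1}\Big(1-\frac{p-1}{p+2j}\Big)=\E U_p^{2m},
\]
because $N>p\ge2$. For $m=0$ and $m=1$, the two extreme terms are equal.
Multiplying by $g_mb_*^m$ and summing gives
$F(b_*\iota_p\iota_p')>\bar F(b_*\iota_p\iota_p')=c$. This contradicts Step 2.
\end{proof}

\begin{proof}[\textsc{Proof of Corollary \ref{c:class}}]
Theorem \ref{th:pos} covers $q=1$, and Theorem \ref{th:neg} covers
$\min(p,q)\ge2$. If $p=1$, then $B$ is a scalar and every test $\varphi(B)$ is
fully invariant. So $\varphi^*$, which is then the usual $F$ test, is maximin by
Proposition \ref{p:HS}.
\end{proof}

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt}
\item Anderson, T. W. and Rubin, H. (1949). Estimation of the parameters of a
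single equation in a complete system of stochastic equations. \emph{Annals of
Mathematical Statistics} 20, 46--63.
\item Bondar, J. V. and Milnes, P. (1981). Amenability: a survey for statistical
applications of Hunt--Stein and related conditions on groups. \emph{Zeitschrift
f\"ur Wahrscheinlichkeitstheorie und verwandte Gebiete} 57, 103--128.
\item Craig, J. W. (1991). A new, simple and exact result for calculating the
probability of error for two-dimensional signal constellations. \emph{IEEE
MILCOM Conference Record}, 571--575.
\item Doko Tchatoka, F. and Dufour, J.-M. (2017). Exogeneity tests, incomplete
models, weak identification and non-Gaussian distributions: invariance and
finite-sample distributional theory. arXiv preprint.
\item Eaton, M. L. (1989). \emph{Group Invariance Applications in Statistics}.
Institute of Mathematical Statistics.
\item Giri, N. and Kiefer, J. (1964a). Local and asymptotic minimax properties
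of multivariate tests. \emph{Annals of Mathematical Statistics} 35, 21--35.
\item Giri, N. and Kiefer, J. (1964b). Minimax character of the $R^2$-test in
the simplest case. \emph{Annals of Mathematical Statistics} 35, 1475--1490.
\item Giri, N., Kiefer, J. and Stein, C. (1963). Minimax character of
Hotelling's $T^2$ test in the simplest case. \emph{Annals of Mathematical
Statistics} 34, 1524--1535.
\item James, W. and Stein, C. (1961). Estimation with quadratic loss.
\emph{Proceedings of the Fourth Berkeley Symposium} 1, 361--379.
\item Kariya, T. (1981). A robustness property of Hotelling's $T^2$-test.
\emph{Annals of Statistics} 9, 211--214.
\item Kiefer, J. (1957). Invariance, minimax sequential estimation, and
continuous time processes. \emph{Annals of Mathematical Statistics} 28,
573--601.
\item Kiefer, J. and Schwartz, R. (1965). Admissible Bayes character of $T^2$-,
$R^2$-, and other fully invariant tests for classical multivariate normal
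problems. \emph{Annals of Mathematical Statistics} 36, 747--770.
\item Lehmann, E. L. and Romano, J. P. (2005). \emph{Testing Statistical
Hypotheses}, 3rd edn. Springer.
\item Linnik, Yu. V., Pliss, V. A. and Shalaevskii, O. V. (1966). On the theory
of Hotelling's test. \emph{Doklady Akademii Nauk SSSR} 168, 743--746.
\item Muirhead, R. J. (1982). \emph{Aspects of Multivariate Statistical Theory}.
Wiley.
\item Schwartz, R. (1967). Locally minimax tests. \emph{Annals of Mathematical
Statistics} 38, 340--359.
\item Shalaevskii, O. V. (1971). Minimax character of Hotelling's $T^2$ test, I;
Minimax character of the $R^2$ test, I. In V. M. Kalinin and O. V. Shalaevskii,
\emph{Investigations in Classical Problems of Probability Theory and
Mathematical Statistics, Part I}. Consultants Bureau.
\item Simaika, J. B. (1941). On an optimum property of two important statistical
tests. \emph{Biometrika} 32, 70--80.
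\item Stein, C. (1956). The admissibility of Hotelling's $T^2$-test.
\emph{Annals of Mathematical Statistics} 27, 616--623.
\item Zellner, A. (1976). Bayesian and non-Bayesian analysis of the regression
model with multivariate Student-$t$ error terms. \emph{Journal of the American
Statistical Association} 71, 400--405.
\end{list}}

\end{document}
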